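# Simply connected fillings are arbitrarily indefinite in every homology cobordism class

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed oriented 3-manifold $Y$ and every $k$, we construct infinitely many hyperbolic 3-manifolds homology cobordant to $Y$ all of whose smooth simply connected fillings have $b^+>k$ and $b^->k$. Sato and Taniguchi proved the case $k=0$, with toroidal examples, for a restricted class of rational homology spheres. Along the way we construct finitely presented perfect groups of arbitrarily large weight.

## 1. Introduction

Unless stated otherwise, manifolds are smooth, compact, connected and oriented, and embeddings of 4-manifolds preserve orientation. A *filling* of $Y$ is a 4-manifold with boundary $Y$. Homology cobordism is over $\mathbb Z$.

The *weight* $w(\pi)$ of a group $\pi$ is the least number of elements that normally generate it. Let $\nu(\pi)$ be the least number of elements that must be killed to obtain a quotient with no nontrivial homomorphism to $SU(2)$. Then $\nu\le w$, and neither number increases on passing to a quotient.

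### Known results

Building on Taubes [T] and Auckly [A], Sato and Taniguchi [ST] proved the following. Suppose a rational homology sphere $Y$ has simply connected definite fillings of both signs. Then infinitely many irreducible toroidal manifolds homology cobordant to $Y$ have no simply connected definite filling. Later work has gone in three directions.

* **Definite fillings.** Daemi [D] and Nozaki–Sato–Taniguchi [NST] obtained further obstructions from the Chern–Simons filtration. Some homology cobordism classes have no definite filling at all [NST, GL]. Imori–Park–Taniguchi [IPT] extended Auckly's argument to many more homology spheres in the trivial class, including hyperbolic ones. These obstructions say nothing once $b^+$ and $b^-$ are both positive.
* **Indefinite fillings.** Daemi–Liu–Miller Eismeier [DLM] proved that Frøyshov's invariant $q_3$ [F] satisfies $-b^+(X)\le q_3(\partial X)\le b^-(X)$ when $\partial X$ is a mod 2 homology sphere and $H_1(X)$ has no 2-torsion. They deduced that the Dehn surgery number of hyperbolic homology spheres is unbounded. Since $q_3$ is a homology cobordism invariant, this bound is constant on each class and vacuous on the trivial class.
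* **Weight.** Chen and Lodha [CL] solved Wiegold's problem by finding finitely presented perfect groups, including groups of hyperbolic homology spheres, of weight at least 2.

### New results

**Theorem A.** *Let $Y$ be any closed 3-manifold and let $k\ge1$. There are infinitely many hyperbolic 3-manifolds $Y'$, with pairwise non-isomorphic fundamental groups, such that:*

1. *$Y'$ is homology cobordant to $Y$.*
2. *Every filling $X$ of $Y'$ satisfies*
$$\min\{b^+(X),b^-(X)\}+\nu(\pi_1X)>k.$$
*In particular, every simply connected filling has $b^+>k$ and $b^->k$, and the fundamental group of every definite filling has weight greater than $k$.*
3. *$w(\pi_1Y')>k$. In particular, $Y'$ is not Dehn surgery on a link in $S^3$ with at most $k$ components.*

*If $Y$ is a rational homology sphere, "hyperbolic" may be replaced by "irreducible and toroidal".*

This contains the main theorem of [ST], removes its hypotheses on $Y$, and replaces the bound $\min(b^+,b^-)\ge1$ by an arbitrary one.

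For $Y=S^3$, each $Y'$ bounds a smooth homology ball, so the term $\nu$ cannot be dropped. By Freedman's theorem it also bounds a contractible topological manifold, so (2) is a smooth phenomenon.

Theorem A rests on two further results.

**Theorem B.** *For every $k\ge 1$ there is an integral homology 4-ball $Z_k$, built from handles of index at most 2, such that every closed 4-manifold $N\supset Z_k$ satisfies $b^+(N)+\nu(\pi_1N)>k$.*

**Theorem C.** *For every $k\ge1$ there is a perfect group $\Pi_k$ with a finite balanced presentation and $w(\Pi_k)>k$.*

We will have $\pi_1Z_k=\Pi_k$. To my knowledge, Theorem A(2) is new even for $Y=S^3$, $k=1$ and simply connected $X$, and Theorem C is new for every $k\ge2$.

### Method

We construct a perfect group with a family of nontrivial $SU(2)$ representations on which $w_3^k\neq0$. We thicken a presentation complex using very large positive framings. A perturbed anti-self-duality equation of very small energy then shows that any closed $N$ containing the thickening and having $b^+(N)\le k$ admits a nontrivial $SU(2)$ representation.

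Several ideas are borrowed. The link between $w_3$ and $b^+$ underlies [F, DLM]. Compactness at small energy is used in the spirit of Fintushel–Stern and Furuta. Our perturbation is a variant of the holonomy perturbations of Donaldson and Floer. It imitates the way positive self-intersection lowers the energy of Kronheimer and Mrowka's singular instantons [KM]. The use of the topology of compact Lie groups to find nontrivial quotients goes back to Gerstenhaber–Rothaus [GR] and Howie [H].

## 2. Perfect groups

Let $G=SU(2)$ be the unit quaternions and let $\mathfrak g=\operatorname{Im}\mathbb H$, with the Euclidean norm. The Klein four-group $D=\langle\mathbf i,\mathbf j\rangle/\{\pm1\}$ acts on both by conjugation.

Fix $k\ge1$. Let $D$ act freely on $\tilde B=S^{2k}\times S^k$, with $\mathbf i$ acting antipodally on the first factor and $\mathbf j$ on the second. Put
$$B=\tilde B/D=\mathbb{RP}^{2k}\times\mathbb{RP}^k,\qquad E=\tilde B\times_D\mathfrak g .$$
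The representation $\mathfrak g$ is the sum of the three nontrivial characters of $D$. So, with $\alpha_1,\alpha_2$ the standard generators of $H^1(B;\mathbb F_2)$,
$$w_{3k}(E^{\oplus k})=\big(\alpha_1\alpha_2(\alpha_1+\alpha_2)\big)^k=\alpha_1^{2k}\alpha_2^k\ne0. \tag{1}$$

Let $\mathcal K$ be the Banach Lie group of continuous $D$-equivariant maps $\tilde B\to G$, and let $\mathcal K_0$ be its identity component. Let $I\subset G$ be a binary icosahedral group containing $\mathbf i$ and $\mathbf j$. It is finite and perfect. We write $[g,f]=gfg^{-1}f^{-1}$.

**Proposition 2.1.** *There is a finitely generated perfect subgroup $\Gamma\subset\mathcal K_0$ whose image under evaluation at any point of $\tilde B$ contains a conjugate of $I$.*

*Proof.* Call an open set $U\subset\tilde B$ *small* if its four $D$-translates are disjoint. Let $C_c(U)$ be the group of continuous maps $U\to G$ equal to 1 outside a compact set. For small $U$, each $f\in C_c(U)$ has a unique extension $f^\sharp\in\mathcal K$ equal to 1 off the translates of $U$. The map $f\mapsto f^\sharp$ is a homomorphism.

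Choose finitely many small sets $U_i$, compactly supported continuous functions $\beta_i:U_i\to[0,1]$, and open sets $V_i\subset\beta_i^{-1}(1)$ whose images cover $B$. For each $g\in I$ choose a logarithm and put
$$g_{(i)}=\big(\exp(\beta_i\log g)\big)^\sharp .$$
This equals $g$ on $V_i$. Call an element of $\mathcal K$ *elementary* if it has the form $[g,f]^\sharp$ with $g\in I$ and $f\in C_c(V_i)$ for some $i$. Elementary elements lie in $\mathcal K_0$, because $G$ is connected.

We claim that each $g_{(i)}$ is a product of elementary elements. It has the form $\exp\sigma$ with $\sigma:\tilde B\to\mathfrak g$ equivariant. Let $\{\phi_j\}$ be a partition of unity on $B$ subordinate to the images of the $V_j$. Then
$$\exp\sigma=\prod_j\exp(\phi_j\sigma/M)^M .$$
For large $M$, each factor is $f^\sharp$ for some $f\in C_c(V_j)$ uniformly close to 1.

Now consider the map $G\times G\to G$ given by $(u,v)\mapsto[\mathbf i,u][\mathbf j,v]$. Its derivative at $(1,1)$ is
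$$(\dot u,\dot v)\mapsto(\mathrm{Ad}_{\mathbf i}-1)\dot u+(\mathrm{Ad}_{\mathbf j}-1)\dot v,$$
which is onto. So the map has a continuous local section taking $1$ to $(1,1)$. Composing $f$ with this section gives $f=[\mathbf i,f_1][\mathbf j,f_2]$ with $f_1,f_2\in C_c(V_j)$. This proves the claim.

Hence there are finite sets $\mathcal S_i\subset C_c(V_i)$ such that the finitely generated group
$$\Gamma=\big\langle\,[g,f]^\sharp : g\in I,\ f\in\mathcal S_i\text{ for some }i\,\big\rangle$$
contains every $g_{(i)}$. The statement about evaluation follows.

For $f\in\mathcal S_i$, the identity $[gg',f]=g[g',f]g^{-1}[g,f]$ gives
$$[gg',f]^\sharp=g_{(i)}\,[g',f]^\sharp\,g_{(i)}^{-1}\,[g,f]^\sharp .$$
Since $g_{(i)}\in\Gamma$, the map $g\mapsto[g,f]^\sharp$ induces a homomorphism from $I$ to the abelianization of $\Gamma$. It is trivial because $I$ is perfect. So every generator of $\Gamma$ dies in the abelianization. ∎

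**Proof of Theorem C.** Take any $k$ elements of $\Gamma$. Their imaginary parts form a section of $E^{\oplus k}$, which has a zero by (1). Evaluation at a point $b\in\tilde B$ over this zero gives a homomorphism $\Gamma\to G/\{\pm1\}$ that kills all $k$ elements. It is nontrivial by Proposition 2.1. Thus $w(\Gamma)>k$.

Let $\gamma_1,\dots,\gamma_q$ generate $\Gamma$. Write $\gamma_i=v_i(\gamma_1,\dots,\gamma_q)$, with $v_i$ in the commutator subgroup of the free group. Then
$$\Pi_k=\langle x_1,\dots,x_q\mid x_1^{-1}v_1,\dots,x_q^{-1}v_q\rangle$$
is perfect and surjects onto $\Gamma$. ∎

Next we join these representations to the trivial one through approximate representations. For a presentation $\langle x_1,\dots,x_m\mid r_1,\dots,r_m\rangle$, define $R:G^m\to\mathbb R$ by
$$R(x)=\Big(\sum_i|r_i(x)-1|^2\Big)^{1/2}.$$
Write $\mathbf 1=(1,\dots,1)$.

**Proposition 2.2.** *For every $\epsilon>0$ there are a balanced presentation of $\Pi_k$ and a continuous $D$-equivariant map $\mathbf x:\tilde B\times[0,1]\to G^m$ such that, for all $b$ and $t$,*
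$$\mathbf x(b,0)=\mathbf 1,\qquad \mathbf x(b,1)\ne\mathbf 1,\qquad R(\mathbf x(b,1))=0,\qquad R(\mathbf x(b,t))<\epsilon .$$

*Proof.* Lift the $\gamma_i$ to elements $\tilde\gamma_i$ of the universal covering group of $\mathcal K_0$. The elements $z_i=\tilde\gamma_i^{-1}v_i(\tilde\gamma)$ are central. Replacing each $\tilde\gamma_i$ by $\tilde\gamma_iz_i$ does not change any $v_i(\tilde\gamma)$, so we may assume that all $z_i=1$.

Represent $\tilde\gamma_i$ by a path $\gamma_i(t)$ from 1 to $\gamma_i$. The loop $\gamma_i(t)^{-1}v_i(\gamma(t))$ is then null-homotopic. So there are continuous maps $y_i:[0,1]^2\to\mathcal K_0$ with
$$y_i(t,0)=y_i(0,u)=y_i(1,u)=1,\qquad y_i(t,1)=\gamma_i(t)^{-1}v_i(\gamma(t)).$$

Choose $M_0$ so that $y_i(t,l/M_0)$ and $y_i(t,(l+1)/M_0)$ are never antipodal at any point of $\tilde B$. Join them pointwise by minimizing geodesics, and divide each geodesic into $M_1$ equal parts. With $M=M_0M_1$, this gives paths $y_{i,0}(t),\dots,y_{i,M}(t)$ in $\mathcal K$, all equal to 1 at $t=0$ and $t=1$. They satisfy
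$$y_{i,0}(t)=1,\qquad y_{i,M}(t)=y_i(t,1),\qquad |y_{i,l-1}(t)^{-1}y_{i,l}(t)-1|\le\pi/M_1 .$$

Present $\Pi_k$ with generators $x_i$ and $y_{i,l}$ for $1\le l<M$, and relators $y_{i,l-1}^{-1}y_{i,l}$ for $1\le l\le M$. Here $y_{i,0}$ stands for the empty word and $y_{i,M}$ for $x_i^{-1}v_i$. There are $m=qM$ generators and $m$ relators.

The paths $\gamma_i(t)$ and $y_{i,l}(t)$ define $\mathbf x$. We have $\mathbf x(b,1)\neq\mathbf 1$ by Proposition 2.1. Finally $R(\mathbf x)^2\le\pi^2qM_0/M_1$, which is less than $\epsilon^2$ for large $M_1$. ∎

## 3. Long handles and a perturbed equation

### The model handle

Fix smooth nondecreasing functions $h,\kappa$ on $[0,\infty)$ such that $h(s)=s$ and $\kappa(s)=0$ near $0$, while $h(s)=1$ and $\kappa(s)=s$ for $s\ge1$.

For an integer $n\ge0$, let $\Delta_n$ be the disc $\{s\le n+4\}$ with polar coordinates $(s,\theta)$. Put
$$H_n=\Delta_n\times\{z=\rho e^{i\varphi}\in\mathbb C:\rho\le2\},$$
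with the product orientation. Set $\Theta=d\varphi-\kappa\,d\theta$, and give $H_n$ the metric
$$ds^2+h^2d\theta^2+|dz-i\kappa z\,d\theta|^2=ds^2+h^2d\theta^2+d\rho^2+\rho^2\Theta^2 .$$

Fix a smooth function $\psi(\rho)$ equal to $-1/2\pi$ near $0$ and to $0$ for $\rho\ge\frac12$. The form
$$\omega=d(\psi\Theta)=\psi'\,d\rho\wedge\Theta-\psi\kappa'\,ds\wedge d\theta$$
extends smoothly across $z=0$. It is closed and has integral 1 on each fibre. On $\{s\ge1\}$, the map
$$T(s,\theta,z)=(s+1,\theta,e^{i\theta}z)$$
preserves the metric and $\omega$.

Fix a smooth nonincreasing function $\chi_0$ equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$, and put $\chi(s)=\chi_0(s-n)$. Since $\omega\wedge\omega=-(\psi^2)'\kappa'\,ds\wedge d\theta\wedge d\rho\wedge d\varphi$, we have
$$\int_{H_n}\chi^2\,\omega\wedge\omega=\int\chi^2\kappa'\,ds\ge n. \tag{2}$$

For $0\le j\le n+2$ put
$$Q_j=\{j\le s\le j+1,\ \rho\le\tfrac12\},\qquad Q_j'=\{j-1<s<j+2,\ \rho<1\}.$$
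Because of $T$, the pairs $(Q'_j,Q_j)$ fall into at most three isometry types. Also $|\chi\omega|$ and $|\nabla(\chi\omega)|$ are bounded independently of $n$.

### The handlebodies

Let $\mathcal P=\langle x_1,\dots,x_m\mid r_1,\dots,r_m\rangle$ be a balanced presentation. Choose a 4-dimensional handlebody $Z(0)$ realizing $\mathcal P$, with one 0-handle, $m$ 1-handles and $m$ 2-handles. Identify each 2-handle with $\{s\le5,\ \rho\le2\}$, preserving orientation, so that it is attached along $s=5$. Choose a metric on $Z(0)$ that equals the model metric on each copy of $H_0=\{s\le4\}$.

Define $Z(n)$ by replacing the part $\{s\le2\}$ of each 2-handle with $\{s\le n+2\}\subset H_n$, glued by $T^n$. This changes only the framings, so $Z(n)$ also realizes $\mathcal P$. It contains disjoint isometric copies $H^1,\dots,H^m$ of $H_n$. Write $\omega_i$ for the form $\chi\omega$ on $H^i$, extended by zero.

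Let $O$ be the interior of $Z(n)$ with the sets $\{s\le n+2\}\subset H^i$ removed. **The open Riemannian manifold $O$ does not depend on $n$.** Neither do the loops
$$\ell_i=\{s=n+3,\ z=0\}\subset H^i\cap O.$$
Fix $p\in O$ and loops $c_1,\dots,c_m$ in $O$, based at $p$, that represent the 1-handles. For each $i$ fix a piecewise smooth free homotopy in $O$ from $\ell_i$ to $r_i(c_1,\dots,c_m)$.

### The equation

Let $N\supset Z(n)$ be a closed 4-manifold, and extend the metric over $N$. We use connections $d+A$ on the trivial $G$-bundle. Let $\operatorname{hol}(A)\in G^m$ be the tuple of holonomies along the $c_j$. Loops are composed in the order that makes holonomy multiplicative.

Fix a path from $p$ to the centre $(0,0)$ of each $H^i$. For $(y,z)\in H^i$, with $y\in\Delta_n$, let $\tau_A(y,z)\in G$ be parallel transport along this path, then radially from $(0,0)$ to $(y,0)$, then radially from $(y,0)$ to $(y,z)$. For $\xi=(\xi_1,\dots,\xi_m)\in\mathfrak g^m$, put $|\xi|^2=\sum|\xi_i|^2$ and
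$$\eta(A,\xi)=\sum_i(\tau_A\,\xi_i\,\tau_A^{-1})\,\omega_i .$$
We study the equation
$$F_A^+=\eta(A,\xi)^+ . \tag{3}$$
It is gauge invariant, where a gauge transformation $u$ acts on $\xi$ by conjugation by $u(p)$. It acts on $\operatorname{hol}(A)$ in the same way.

## 4. The a priori estimate

We use three standard results; see [U] and [W, Theorems A, B and F].

* **(U1)** On the Euclidean unit 4-ball, a smooth connection with $\|F\|_{L^2}$ below a universal constant has a connection form $a$ with $d^*a=0$ and $\|a\|_{W^{1,2}}\le C\|F\|_{L^2}$.
* **(U2)** On a closed 4-manifold, a sequence of $W^{1,6}$ connections with curvature bounded in $L^6$ has, after gauge transformations, a subsequence converging weakly in $W^{1,6}$.
* **(U3)** Fix a $W^{1,6}$ connection $\hat A$ on a closed 4-manifold and $c>0$. If $\|A-\hat A\|_{W^{1,6}}\le c$ and $\|A-\hat A\|_{L^6}$ is small enough, a gauge transformation of $A$ achieves $d_{\hat A}^*(A-\hat A)=0$. It increases these two norms by at most a constant factor.

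**Lemma 4.1.** *There is a universal $\epsilon_0>0$ with the following property. Let $Q$ be a compact subset of a Riemannian 4-manifold $U$ without boundary, not necessarily compact. There is a constant $C(U,Q)$ such that every smooth connection on $U$ with $\|F_A\|_{L^2(U)}\le\epsilon_0$ and $\sup_U|F_A^+|\le1$ satisfies*
$$\sup_Q|F_A|\le C(U,Q)\Big(\|F_A\|_{L^2(U)}+\sup_U|F^+_A|+\sup_U|\nabla_AF_A^+|\Big).$$

*Proof.* Let $\mu$ be the quantity in brackets. Let $\mu_0\le1+\epsilon_0$ be the sum of its first two terms. Work in a normal coordinate ball so small that, rescaled to unit size, its metric is close to the Euclidean one. Use the gauge (U1).

The operator $d^*\oplus d^+$ is elliptic, and $d^+a=F^+-(a\wedge a)^+$. For a cutoff function $\beta$ we get, on the rescaled ball and with a universal constant,
$$\|\beta a\|_{W^{1,3}}\le C\big(\|F^+\|_{L^3}+\|a\|_{L^3}+\|a\|_{L^4}\|\beta a\|_{L^{12}}\big).$$
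Since $W^{1,3}\subset L^{12}$ and $\|a\|_{L^4}\le C\epsilon_0$, the last term can be absorbed when $\epsilon_0$ is small.

Now pass to successively smaller balls, letting constants depend on the ball. We have $\|a\|_{L^{12}}\le C\mu_0$. Hence $\|a\wedge a\|_{L^6}\le C\mu_0$, and so $\|a\|_{C^0}\le C\|a\|_{W^{1,6}}\le C\mu_0$. It follows that $F^+$ and $a\wedge a$ have $W^{1,6}$ norm at most $C\mu$. Therefore $\|a\|_{C^1}\le C\|a\|_{W^{2,6}}\le C\mu$. Finitely many of the smallest balls cover $Q$. ∎

The next proposition is the key step. It is essential that $\delta$ does not depend on the presentation.

**Proposition 4.2.** *There is a universal $\delta>0$ with the following property. For each balanced presentation $\mathcal P$ and all sufficiently large $n$, every smooth solution of (3) with $n|\xi|\le\delta$, on any closed $N\supset Z(n)$, satisfies*
$$n|\xi|\le4R(\operatorname{hol}A).$$

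*Proof.* Constants $C$ are universal. Constants $C'$ may depend on $\mathcal P$, on $O$, and on the loops and homotopies chosen in $O$, but not on $n$ or $N$. Write $F=F_A$, $\eta=\eta(A,\xi)$ and $R=R(\operatorname{hol}A)$, and assume $n\geq1$.

*Step 1: energy.* The bundle is trivial, so $\int_N\langle F\wedge F\rangle=0$. Therefore
$$\|F\|_{L^2(N)}^2=2\|\eta^+\|^2_{L^2}\le Cn|\xi|^2 . \tag{4}$$
For small $\delta$ we thus have $\|F\|_{L^2}\le\epsilon_0$ and $|F^+|\le1$, so Lemma 4.1 applies on every open subset of $N$.

The form $F-\eta$ is anti-self-dual, so $\int\langle(F-\eta)\wedge(F-\eta)\rangle\le0$. With (2) this gives
$$n|\xi|^2\le\int_N\langle\eta\wedge\eta\rangle\le2\int_N\langle F\wedge\eta\rangle . \tag{5}$$

*Step 2: the radial gauge.* Let $f_{ij}$ be the maximum of $|F|$ on $Q_j\subset H^i$, and put $S_i=\sum_{j=0}^{n+2}f_{ij}$. Trivialize the bundle over $H^i$ using $\tau_A$. In this gauge $\eta=\xi_i\chi\omega$. The connection form $a$ satisfies $a(\rho\partial_\rho)=0$ everywhere and $a(\partial_s)=0$ on $\{z=0\}$.

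Write $a=a_0+a_1$, where $a_0$ is the pullback to $H^i$ of the restriction of $a$ to $\{z=0\}$. Then $a_0=a_\theta\,d\theta$, where
$$a_\theta(s,\theta)=\int_0^sF(\partial_s,\partial_\theta)\big|_{(s',\theta,0)}\,ds' .$$
With $\lambda_\sigma(y,z)=(y,\sigma z)$, Cartan's formula gives
$$a_1=\int_0^1\lambda_\sigma^*(\iota_{\rho\partial_\rho}F)\,\frac{d\sigma}\sigma .$$
The function $h$ is nondecreasing, and $\lambda_\sigma$ is 1-Lipschitz for $\sigma\le1$. Hence on $Q_j$,
$$|a_0|\le CS_i,\qquad|a_1|\le Cf_{ij},\qquad|a\wedge a|\le CS_if_{ij}. \tag{6}$$
The last bound uses $a_0\wedge a_0=0$.

*Step 3: curvature bounds.* By (3) and (6), on all of $H^i$ we have
$$|F^+|+|\nabla_AF^+|\le C|\xi_i|(1+S_i). \tag{7}$$
Lemma 4.1 for the pairs $(Q_j',Q_j)$ gives
$$f_{ij}\le C\big(\|F\|_{L^2(Q'_j)}+|\xi_i|(1+S_i)\big).$$
The $Q'_j$ have bounded overlap. Summing over $j$ and using Cauchy–Schwarz,
$$S_i\le C\big(\sqrt n\,\|F\|_{L^2(H^i)}+n|\xi_i|+\delta S_i\big).$$
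For small $\delta$ the last term is absorbed. Squaring, summing over $i$ and using (4), we obtain, again for small $\delta$,
$$\sum_iS_i^2\le Cn^2|\xi|^2\le1,\qquad\text{and hence}\qquad f_{ij}\le C\sqrt n\,|\xi| . \tag{8}$$

*Step 4: flux and holonomy.* On $H^i$ we have $F=da+a\wedge a$. By (6), the term $a\wedge a$ contributes at most $C|\xi_i|S_i^2$ to $\int_{H^i}\langle F\wedge\eta\rangle$. By Stokes' theorem, $da$ contributes
$$-\int_{H^i}d\chi\wedge\langle a,\xi_i\rangle\wedge\omega .$$
This integrand is supported in $Q_{n+1}$, so the part coming from $a_1$ is at most $C|\xi_i|f_{i,n+1}$. By integration along the fibres, the part coming from $a_0$ equals
$$\int_{n+1}^{n+2}(-\chi'(s))\,\langle J(s),\xi_i\rangle\,ds,\qquad\text{where }J(s)=\int_0^{2\pi}a_\theta(s,\theta)\,d\theta .$$
Here $-\chi'$ is a probability density, and on its support $|J(s)-J(n+3)|\le C(f_{i,n+1}+f_{i,n+2})$.

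Let $g_i$ be the holonomy around $\ell_i$ in this gauge. It equals $g(2\pi)$, where $g'=-a_\theta g$ and $g(0)=1$. Since $|g(\theta)-1|\le\int|a_\theta|\,d\theta$, we have
$$|g_i-1+J(n+3)|\le\Big(\int_0^{2\pi}|a_\theta|\,d\theta\Big)^2\le CS_i^2 .$$
Combining these estimates with (8),
$$\int_{H^i}\langle F\wedge\eta\rangle\le|\xi_i|\big(|g_i-1|+C\sqrt n\,|\xi|+CS_i^2\big). \tag{9}$$

On $O$ we have $F^+=0$. By Lemma 4.1 and (4), $|F|\le C'\sqrt n\,|\xi|$ on the images of the fixed homotopies. Under a free homotopy of a loop, the conjugation-invariant quantity $|\text{holonomy}-1|$ changes by at most the area of the homotopy times the supremum of $|F|$ on its image. So
$$|g_i-1|\le|r_i(\operatorname{hol}A)-1|+C'\sqrt n\,|\xi| . \tag{10}$$

*Step 5: conclusion.* Insert (9) and (10) in (5), and use (8) and Cauchy–Schwarz:
$$n|\xi|^2\le2|\xi|R+C'\sqrt n\,|\xi|^2+Cn^2|\xi|^3\le2|\xi|R+\Big(\frac{C'}{\sqrt n}+C\delta\Big)n|\xi|^2 .$$
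Choose $\delta$ with $C\delta\le\frac14$, and take $n$ so large that $C'/\sqrt n\le\frac14$. Then $n|\xi|\le4R$. ∎

## 5. Proof of Theorem B

Take $\delta$ from Proposition 4.2. Apply Proposition 2.2 with $\epsilon=\delta/4$ to obtain $\mathcal P$ and $\mathbf x$. Then fix $n$ large enough for Proposition 4.2, and put $Z_k=Z(n)$. Since $\mathcal P$ is a balanced presentation of the perfect group $\Pi_k$, the manifold $Z_k$ is an integral homology ball.

Suppose that $N\supset Z_k$ is closed and $b^+(N)+\nu(\pi_1N)\le k$. We derive a contradiction.

### Step 1: reduction

Since $Z_k$ is a regular neighbourhood of a 2-complex, loops in $N$ can be moved off $Z_k$. Surgery on a loop raises the Euler characteristic by 2, preserves the signature, and does not raise $b_1$. So it raises $b^+$ by at most 1.

Perform $\nu(\pi_1N)$ suitable surgeries, and then take connected sums with copies of $\mathbb{CP}^2$, all away from $Z_k$. We may thus assume
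$$\operatorname{Hom}(\pi_1N,G)=\{1\},\qquad b^+(N)=k .$$
In particular $b_1(N)=0$.

### Step 2: regularity and compactness

We use $W^{1,6}$ connections and $W^{2,6}$ gauge transformations. Let $\mathcal B$ be the space of connections modulo gauge transformations with $u(p)=1$. This action is free, and $\mathcal B$ is the usual Banach manifold of framed connections [DK, §5.1]. The group $D$ acts on it by constant gauge transformations.

Parallel transport is given by an everywhere convergent series of iterated integrals. So $\eta$, with values in $C^0$, and $\operatorname{hol}$ are smooth functions of $(A,\xi)\in C^0\times\mathfrak g^m$. The inclusion $W^{1,6}\subset C^0$ is compact, so the derivative of $\eta$ is a compact operator into $L^6$.

*Every solution of (3) is gauge equivalent to a smooth one.* By (U3) and the symmetry of the Coulomb condition, we may assume $d_{A_0}^*(A-A_0)=0$ for some smooth $A_0$. We have $A\in C^{0,1/3}$. If $A\in C^{l,1/3}$, then $\tau_A$ and $\eta$ lie in $C^{l,1/3}$, because the paths defining $\tau_A$ depend smoothly on their endpoint. Schauder theory for $d_{A_0}^*\oplus d^+_{A_0}$ then gives $A\in C^{l+1,1/3}$. Thus $A$ is smooth.

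*The space*
$$\mathcal M=\{([A],\xi)\in\mathcal B\times\mathfrak g^m:\ (3)\text{ holds and }n|\xi|\le\delta\}$$
*is compact.* By (4), (7), (8) and Lemma 4.1 with $U=Q=N$, the quantity $\sup_N|F_A|$ is bounded on $\mathcal M$. Take a sequence $(A_l,\xi^l)$ in $\mathcal M$. By (U2) and (U3), after gauge transformations and passage to a subsequence, we have:

* $A_l\to A$ weakly in $W^{1,6}$ and uniformly;
* $\xi^l\to\xi$;
* $d_A^*(A_l-A)=0$.

The limit solves (3). With $a_l=A_l-A$,
$$d_A^+a_l=\big(\eta(A_l,\xi^l)-\eta(A,\xi)-a_l\wedge a_l\big)^+\longrightarrow0$$
uniformly. So $a_l\to0$ in $W^{1,6}$ by the elliptic estimate. Since $G$ is compact, a further subsequence converges modulo based gauge transformations.

Finally, suppose $([A],\xi)\in\mathcal M$ and $R(\operatorname{hol}A)=0$. Then $\xi=0$ by Proposition 4.2, and $A$ is flat by (4). By Step 1, $A$ is trivial. Thus
$$([A],\xi)\in\mathcal M,\quad R(\operatorname{hol}A)=0\quad\Longrightarrow\quad([A],\xi)=([0],0). \tag{11}$$

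### Step 3: a Fredholm problem of index one

By (11) and Proposition 2.2, $\mathbf x(\tilde B\times\{1\})$ misses the compact set $\operatorname{hol}(\mathcal M)$. View $\mathbf x$ as a section of a fibre bundle over $B\times[0,1]$, and replace it by a uniformly close smooth section. We can retain the properties
$$\mathbf x(b,0)=\mathbf 1,\qquad R(\mathbf x(b,t))<\delta/4,\qquad\mathbf x(b,1)\notin\operatorname{hol}(\mathcal M). \tag{12}$$

Consider the open subset of $\mathcal B\times\mathfrak g^m\times\tilde B\times[0,1]$ on which $n|\xi|<\delta$ and $\operatorname{Re}\big(\operatorname{hol}_j(A)\,\mathbf x_j(b,t)^{-1}\big)>0$ for all $j$. Let $\mathcal C$ be its quotient by the free diagonal action of $D$. This is a Banach manifold whose boundary lies at $t=0$ and $t=1$. The formula
$$\Psi(A,\xi,b,t)=\Big(F_A^+-\eta(A,\xi)^+,\ \big(\operatorname{Im}(\operatorname{hol}_j(A)\,\mathbf x_j(b,t)^{-1})\big)_{j=1}^m\Big)$$
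defines a smooth section of a bundle over $\mathcal C$ with fibre $L^6(\Lambda^+\otimes\mathfrak g)\oplus\mathfrak g^m$.

The set
$$\{([A],\xi,b,t)\in\mathcal M\times\tilde B\times[0,1]:\operatorname{hol}A=\mathbf x(b,t)\}$$
is compact. On it, Proposition 4.2 and (12) give the strict inequality $n|\xi|<\delta$. So its quotient by $D$ is exactly $\Psi^{-1}(0)$, which is therefore compact.

The anti-self-duality operator on framed connections has index $3(b_1-b^+)=-3k$, and $\eta$ contributes a compact term. The variables $\xi$, $b$, $t$ add $3m+3k+1$ to the index, and the holonomy equations subtract $3m$. Hence $\Psi$ is Fredholm of index 1.

### Step 4: the boundary

By (12), $\Psi$ has no zeros at $t=1$. By (11), its zeros at $t=0$ are the classes of the points $([0],0,b,0)$. They form a copy of $B$.

Along $B$, the derivative of $\Psi|_{\partial\mathcal C}$ vanishes on $TB$. In the remaining directions it is $L\otimes\mathrm{id}_{\mathfrak g}$, where
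$$L:\frac{W^{1,6}(T^*N)}{dW^{2,6}(N)}\oplus\mathbb R^m\to L^6(\Lambda^+)\oplus\mathbb R^m,\qquad L(a,v)=\Big(d^+a-\sum_iv_i\omega_i^+,\ \Big(-\oint_{c_j}a\Big)_j\Big).$$
The operator $L$ has index $-k$.

We claim that $L$ is injective. Let $L(a,v)=0$. Choose $a$ coclosed, so that it is smooth. For real $\epsilon$, put $(A,\xi)=(\epsilon a\,\mathbf i,\epsilon v\,\mathbf i)$. Then $A\wedge A=0$ and $\tau_A$ commutes with $\mathbf i$, so $(A,\xi)$ solves (3) exactly. Also $\operatorname{hol}A=\mathbf 1$. For small $\epsilon\ne0$, (11) gives $v=0$. Then $d^+a=0$, so $a$ is closed, and it is exact because $b_1(N)=0$. This proves the claim.

Therefore $\dim\operatorname{coker}L=k$. Along $B$, the derivative of $\Psi|_{\partial\mathcal C}$ has kernel exactly $TB$, and its cokernel bundle is
$$\tilde B\times_D(\operatorname{coker}L\otimes\mathfrak g)\cong E^{\oplus k}.$$

### Step 5: counting modulo 2

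The manifold $\mathcal C$ has smooth bump functions, since the sixth power of the $W^{1,6}$ norm is smooth. By compactness, there are smooth sections $\sigma_1,\dots,\sigma_d$ that span the cokernels of the derivatives of $\Psi$ and of $\Psi|_{\partial\mathcal C}$ at all their zeros. Near $\Psi^{-1}(0)\times\{0\}$, the set
$$\Big\{(c,v)\in\mathcal C\times\mathbb R^d:\Psi(c)=\sum_l v_l\sigma_l(c)\Big\}$$
is then a possibly noncompact manifold $\mathcal N$ of dimension $d+1$, with boundary over $\partial\mathcal C$.

The projection $v:\mathcal N\to\mathbb R^d$ has compact zero set. Choose a compact neighbourhood $\mathcal N'$ of this set. Choose a common regular value $v_0$ of $v$ and $v|_{\partial\mathcal N}$ that is small enough not to be attained on the frontier of $\mathcal N'$. Then $v^{-1}(v_0)\cap\mathcal N'$ is a compact 1-manifold, so it has an even number of boundary points.

On the other hand, by Step 4 the map $v|_{\partial\mathcal N}$ vanishes exactly on $B$. There its derivative has kernel $TB$ and cokernel bundle $E^{\oplus k}$. By the excess intersection formula, the number of preimages near $B$ of a small regular value is congruent modulo 2 to
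$$\langle w_{3k}(E^{\oplus k}),[B]\rangle .$$
By (1), this is odd. This contradiction proves Theorem B. ∎

## 6. Proof of Theorem A

We use the following result of Cha and Orr [CO, Theorem 4.1, applied to the identity of $\pi_1M$ with integer coefficients]. It refines a theorem of Myers.

> For every closed 3-manifold $M$ there is a homology cobordism $W$ from $M$ to a closed hyperbolic 3-manifold $Y'$ such that $\pi_1Y'\to\pi_1W$ is onto and the identity of $\pi_1M$ extends to a homomorphism $\pi_1W\to\pi_1M$.

By the Lickorish–Wallace theorem, $-Y$ bounds a manifold $X_0$ made of one 0-handle and some number $c$ of 2-handles. Put
$$Z=Z_{k+c},\qquad\Sigma=\partial Z,\qquad M=Y\#\Sigma\#(-\Sigma).$$
Take $W$ and $Y'$ from the quoted result.

For the toroidal variant, use [ST, Proposition 1.2] instead. When $Y$ is a rational homology sphere, it gives a homology cobordism $W$ from $Y\#\Sigma\#(-\Sigma)$ to an irreducible toroidal $Y'$, with $\pi_1Y'\to\pi_1W$ onto and $\pi_1M\to\pi_1W$ bijective. The rest of the proof is the same in both cases.

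**Proof of (1).** Since $Z$ is a homology ball, $(Y\times[0,1])\natural Z\natural(-Z)$ is a homology cobordism from $Y$ to $M$. Compose it with $W$.

**Proof of (2).** Put
$$P=\big(X_0\,\natural\,(-Z)\,\natural\,Z\big)\cup_M(-W).$$
Then $\partial P=-Y'$ and $b_2(P)=c$. The first piece has only handles of index at most 2, so $\pi_1M$ surjects onto its fundamental group. By van Kampen's theorem, $\pi_1W\to\pi_1P$ is onto. Hence $\pi_1Y'\to\pi_1P$ is onto.

Let $X$ be a filling of $Y'$, and put $N=X\cup_{Y'}P$. Then $\pi_1X\to\pi_1N$ is onto, so $\nu(\pi_1N)\le\nu(\pi_1X)$.

With real coefficients, the image of $H_2(X)$ in $H_2(N)$ has codimension at most
$$\dim H_2(N,X)=\dim H_2(P,\partial P)=c.$$
Intersecting a maximal definite subspace of $H_2(N)$ with this image shows that $b^\pm(N)\le b^\pm(X)+c$.

Both $N$ and $-N$ contain $Z_{k+c}$. So Theorem B gives, for each sign,
$$k+c<b^\pm(N)+\nu(\pi_1N)\le b^\pm(X)+c+\nu(\pi_1X).$$
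This proves (2).

**Proof of (3).** There are surjections $\pi_1Y'\to\pi_1M\to\pi_1\Sigma\to\pi_1Z=\Pi_{k+c}$. So $w(\pi_1Y')>k$ by Theorem C. The fundamental group of a Dehn surgery on a link in $S^3$ is normally generated by one meridian for each component, which gives the last statement of (3).

**Infinitely many examples.** Repeat the construction with $k$ replaced by $w(\pi_1Y')$, and iterate. All the resulting manifolds satisfy (1)–(3) for the original $k$, and their fundamental groups have strictly increasing weights. ∎

## References

[A] D. Auckly, *Surgery numbers of 3-manifolds: a hyperbolic example*, in Geometric Topology (Athens, GA, 1993), AMS/IP, 1997.

[CL] L. Chen and Y. Lodha, *The Wiegold problem and free products of left-orderable groups*, arXiv:2510.26073.

[CO] J. C. Cha and K. Orr, *Hidden torsion, 3-manifolds, and homology cobordism*, J. Topol. 6 (2013); arXiv:1101.4092.

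[D] A. Daemi, *Chern–Simons functional and the homology cobordism group*, Duke Math. J. 169 (2020).

[DK] S. Donaldson and P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford, 1990.

[DLM] A. Daemi, X. Liu and M. Miller Eismeier, *Instantons, indefinite 4-manifolds, and Dehn surgery*, arXiv:2608.27904.

[F] K. Frøyshov, *Mod 2 instanton homology and 4-manifolds with boundary*, preprint.

[GL] M. Golla and K. Larson, *3-manifolds that bound no definite 4-manifold*, arXiv:2012.12929.

[GR] M. Gerstenhaber and O. Rothaus, *The solution of sets of equations in groups*, Proc. Nat. Acad. Sci. USA 48 (1962).

[H] J. Howie, *A proof of the Scott–Wiegold conjecture on free products of cyclic groups*, J. Pure Appl. Algebra 173 (2002).

[IPT] H. Imori, J. Park and M. Taniguchi, *Unknotting number, ribbon concordance, and singular instantons*, arXiv:2607.12768.

[KM] P. Kronheimer and T. Mrowka, *Gauge theory for embedded surfaces, I*, Topology 32 (1993).

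[NST] Y. Nozaki, K. Sato and M. Taniguchi, *Filtered instanton Floer homology and the homology cobordism group*, J. Eur. Math. Soc. 26 (2024).

[ST] K. Sato and M. Taniguchi, *Rational homology 3-spheres and simply connected definite bounding*, Algebr. Geom. Topol. 20 (2020); arXiv:1808.09135.

[T] C. Taubes, *Gauge theory on asymptotically periodic 4-manifolds*, J. Differential Geom. 25 (1987).

[U] K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. 83 (1982).

[W] K. Wehrheim, *Uhlenbeck Compactness*, European Mathematical Society, 2004.
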